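\documentclass{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{clm}[thm]{Claim}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\co}{\operatorname{co}}
\newcommand{\Asym}{\operatorname{Asym}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Exc}{\mathcal{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cH}{\mathcal{H}}

\title{Sharp Quantitative Stability for the Riesz-Sobolev\\ Inequality in the Borderline Case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Burchard showed that the extremal sets in the Riesz-Sobolev inequality are homothetic ellipsoids when their volume radii satisfy the strict triangle inequalities, and arbitrary homothetic convex bodies when one radius is the sum of the other two. Christ proved a sharp stability theorem in the first case. We settle the second. In $\R^n$, the deficit controls the $(n+3)$-rd power of the distance to the extremizers, and this power is optimal for every $n\geq2$. More generally, we prove a stability theorem for the Brunn-Minkowski inequality in which an $\eps$-fraction of the sums may be discarded. If the remaining sums have deficit $\delta$, then each of the two sets is within $O(\delta+\eps^{2/(n+3)})$ of a convex body, and for small $\delta$ both are within $O(\delta^{1/2}+\eps^{1/(n+3)})$ of translates of the same one. All four exponents are optimal for $n\geq 2$.
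\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Once the equality cases of a geometric inequality are known, one can ask how far from them a configuration with small deficit can be. Sharp answers are available for the Brunn-Minkowski inequality \cite{FMP09,FvHT23} and for the Riesz-Sobolev inequality in its non-degenerate range \cite{Chr17}. This paper concerns the case in which the two inequalities meet, and which neither answer covers.

\subsection{The Riesz-Sobolev inequality}

For a set $E\subset\R^n$ of finite measure, let $E^*$ be the ball of the same measure centred at the origin. The Riesz-Sobolev inequality \cite{Rie30,Sob38} says that
\begin{equation}\label{eq:RS}
\int_{E_3}\one_{E_1}*\one_{E_2}\,dx\leq\int_{E_3^*}\one_{E_1^*}*\one_{E_2^*}\,dx.
\end{equation}
Its equality cases were found by Burchard \cite{Bur96}, and they depend on the radii $r_j=|E_j|^{1/n}>0$. If each radius is less than the sum of the other two, the triple is called \emph{strictly admissible}, and the extremizers are homothetic ellipsoids. In the \emph{borderline} case one radius equals the sum of the others, and by the symmetries of \eqref{eq:RS} we may take $r_3=r_1+r_2$. The right-hand side is then $|E_1||E_2|$, and equality holds exactly when, up to null sets,
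\begin{equation}\label{eq:extremal}
E_j=r_jK+v_j,\qquad K\text{ a convex body with }|K|=1,\qquad v_3=v_1+v_2.
\end{equation}

For strictly admissible triples, Christ obtained stability first on the line \cite{Chr13}, then qualitatively in all dimensions \cite{Chr15}, and finally in sharp form \cite{Chr17}: the deficit in \eqref{eq:RS} controls the square of the distance to the extremizers. See also \cite{CM17} for a related estimate with a decreasing kernel. Christ notes in \cite{Chr17} that his bound is false in the borderline case, and leaves that case aside. His proof rests on an expansion around balls, whereas the family \eqref{eq:extremal} is infinite-dimensional and has no smoothness.

\subsection{The Brunn-Minkowski inequality}

If $|A|=|B|=1$ and $\lambda\in(0,1/2]$, the Brunn-Minkowski inequality gives $|\lambda A+(1-\lambda)B|\geq1$. We will use two results on its stability. The first is due to Figalli, Maggi and Pratelli \cite{FMP09,FMP10}, and is trivial when $n=1$.\footnote{We write $O_{n,\lambda}(a)$ and $\Omega_{n,\lambda}(a)$ for quantities that are, respectively, at most and at least $a$ times a positive constant depending only on the subscripts.}

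\begin{thm}\label{thm:FMP}
Let $X,Y\subset\R^n$ be convex bodies and let $\sigma=\max\{|X|/|Y|,|Y|/|X|\}^{1/n}$. Then $Y$ has a homothetic copy $Y'$ with $|Y'|=|X|$ and
$$\left(\frac{|X\triangle Y'|}{|X|}\right)^2\leq O_n(\sigma)\left(\frac{|X+Y|^{1/n}}{|X|^{1/n}+|Y|^{1/n}}-1\right).$$
\end{thm}

The second is Christ's qualitative theorem \cite{Chr12}, which was made effective by Figalli and Jerison \cite[Theorems 1.1 and 1.3]{FJ17}.

\begin{thm}\label{thm:FJ}
For all $n\in\mathbb N$, $\lambda\in(0,1/2]$ and $\eta>0$ there is $\xi>0$ with the following property. If $0<|A|=|B|<\infty$ and $|\lambda A+(1-\lambda)B|\leq(1+\xi)|A|$, then there are a convex set $K$ and $w\in\R^n$ such that $A\subset K$, $B\subset K+w$ and $|K|\leq(1+\eta)|A|$.
\end{thm}

The optimal rates were found by van Hintum, Spink and Tiba \cite{vHST22} for $A=B$, and by Figalli, van Hintum and Tiba \cite{FvHT23} in general. If $|A|=|B|=1$ and $|\lambda A+(1-\lambda)B|\leq1+\delta$ with $\delta$ small, then each set is within $O_{n,\lambda}(\delta)$ of its convex hull, and both are within $O_n(\sqrt{\delta/\lambda})$ of translates of one convex body.

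\subsection{Restricted sumsets}

For measurable $A,B,C\subset\R^n$, let
$$\Exc(A,B,C):=\big|\{(x,y)\in A\times B:\ \lambda x+(1-\lambda)y\notin C\}\big|$$
be the measure of the set of exceptional pairs. When $|A|=|B|=|C|=1$, this is the relative deficit in \eqref{eq:RS} of the borderline triple $(\lambda A,(1-\lambda)B,C)$. The borderline problem therefore asks for a stability theory for the Brunn-Minkowski inequality in which only \emph{most} sums are known to lie in a small set. The theorems above do not apply under this hypothesis, since the full sumset may be arbitrarily large.

Lower bounds for the volume of such restricted sums go back to Szarek and Voiculescu \cite{SV96}. For two sets of integers of the same size, Shao and Xu \cite{SX17} proved a version of Freiman's $3k-4$ theorem that allows an $\eps$-fraction of exceptional pairs at a cost of order $\eps^{1/2}$. In arbitrary abelian groups, Shao \cite{Sha19} showed that one can pass to large subsets whose full sumset is hardly larger than the restricted one. Together with Theorem~\ref{thm:FJ}, his method gives qualitative stability in $\R^n$. It relies on a removal lemma, however, and he also showed that his theorem does not hold with polynomial bounds. For $n\geq2$ we are not aware of an earlier estimate with any power of $\eps$.

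\subsection{Main results}

Given sets $E_1,E_2,E_3$ with radii $r_j=|E_j|^{1/n}$, put
$$\Asym(E_1,E_2,E_3):=\inf\ \max_{j}\frac{|E_j\triangle(r_jK+v_j)|}{|E_j|},$$
where the infimum is over all $K$ and $v_j$ as in \eqref{eq:extremal}. Our first result is the sharp quantitative form of Burchard's theorem in the borderline case.

\begin{thm}\label{thm:main}
Let $n\in\mathbb N$ and $\lambda\in(0,1/2]$. There is $c_{n,\lambda}>0$ such that the following holds. If $E_1,E_2,E_3\subset\R^n$ have positive finite measure, $r_3=r_1+r_2$ and $\min\{r_1,r_2\}=\lambda r_3$, then
$$\int_{E_3}\one_{E_1}*\one_{E_2}\,dx\leq\Big(1-c_{n,\lambda}\Asym(E_1,E_2,E_3)^{n+3}\Big)|E_1||E_2|.$$
For $n\geq2$, the exponent $n+3$ cannot be lowered.
\end{thm}

This is a special case of the next theorem, which allows both exceptional pairs and excess volume.

\begin{thm}\label{thm:robust}
Let $n\in\mathbb N$, $\lambda\in(0,1/2]$, $\delta\geq0$ and $\eps\in(0,1]$. Let $A,B,C\subset\R^n$ be measurable sets such that
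\begin{itemize}
\item $|A|=|B|=1$,
\item $|C|\leq1+\delta$, and
\item $\Exc(A,B,C)\leq\eps$.
\end{itemize}
Then there are convex bodies $P,Q$ with
\begin{equation}\label{eq:linear}
|A\triangle P|+|B\triangle Q|+|C\triangle(\lambda P+(1-\lambda)Q)|=O_{n,\lambda}\big(\delta+\eps^{\frac2{n+3}}\big).
\end{equation}
Moreover, there are a convex body $K$ with $|K|=1$ and a vector $w$ with
\begin{equation}\label{eq:root}
|A\triangle K|+|B\triangle(K+w)|+|C\triangle(K+(1-\lambda)w)|\leq O_n\big(\sqrt{\delta/\lambda}\big)+O_{n,\lambda}\big(\delta+\eps^{\frac1{n+3}}\big).
\end{equation}
\end{thm}

Taking $A=B=C$ and $\lambda=1/2$ shows how close to convex a set must be if it contains most of its midpoints.

\begin{cor}\label{cor:midpoint}
Let $A\subset\R^n$ have positive finite measure. Suppose that the midpoint of two independent uniform points of $A$ lies outside $A$ with probability at most $\eps>0$. Then $|A\triangle P|=O_n(\eps^{2/(n+3)})|A|$ for some convex body $P$.
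\end{cor}

Convexity tests of this kind are known to be weak in high dimension \cite{RV04,BB20}. Corollary~\ref{cor:midpoint} gives the exact rate in each fixed dimension.

\begin{rmk}
The exponents in \eqref{eq:linear} and Corollary~\ref{cor:midpoint} are optimal for all $n$, and those of the leading terms in \eqref{eq:root} are optimal for $n\geq2$; see Section~\ref{sec:sharp}. On the line all convex bodies are homothetic, so \eqref{eq:linear} gives Theorem~\ref{thm:main} with exponent $2$. The factor $\lambda^{-1/2}$ is optimal already for boxes \cite{FvHT23}. We make no such claim for the other constants, which pass through the triangle removal lemma and are very large.
\end{rmk}

\begin{rmk}
For $\delta>0$ and $\eps$ small enough, Theorem~\ref{thm:robust} contains the two sharp estimates of \cite{FvHT23} in their symmetric difference form. We do not use those estimates, so this gives another proof of them. The results of \cite{FvHT23} also provide convex sets that \emph{contain} $A$ and $B$. No such conclusion is possible once exceptional pairs are allowed, because a small piece of $A$ can be moved arbitrarily far away.
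\end{rmk}

\subsection{Proof of Theorems~\ref{thm:main} and \ref{thm:robust}}

It is convenient to eliminate the set $C$. For $s>0$ define
$$\rho_{A,B}:=\frac{\one_{\lambda A}*\one_{(1-\lambda)B}}{\lambda^n(1-\lambda)^n},\qquad V_s(A,B):=\int_{\R^n}\min\{\rho_{A,B}/s,\,1\}\,dz.$$
The integral of $\rho_{A,B}$ over the complement of $C$ is $\Exc(A,B,C)$. Hence, for every measurable $C$,
\begin{equation}\label{eq:V}
|\{\rho_{A,B}\geq s\}|\leq V_s(A,B)\leq|C|+\frac{\Exc(A,B,C)}{s},
\end{equation}
and the second inequality is an equality for $C=\{\rho_{A,B}\geq s\}$. One can think of $V_s$ as the volume of the set of $s$-popular sums. The Riesz-Sobolev inequality shows that it is smallest for balls (cf.\ \cite{Chr17}), which gives the following bound. The exponent is the one familiar from floating bodies \cite{BL88}.

\begin{lem}\label{lem:lower}
If $|A|=|B|=m\leq1$, then $V_s(A,B)\geq m-O_n(s^{2/(n+1)})$ for all $s>0$. In particular, if $\Exc(A,B,C)\leq\eps$ with $\eps>0$, then $|C|\geq m-O_n(\eps^{2/(n+3)})$.
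\end{lem}

Most of the paper is devoted to the corresponding linear stability statement.

\begin{thm}\label{thm:popular}
Given $n\in\mathbb N$ and $\lambda\in(0,1/2]$ there is $d=d_{n,\lambda}>0$ such that the following holds. Let $s>0$ and $D\geq0$ satisfy $s+D\leq d$, and let $|A|=|B|=1$ and $V_s(A,B)\leq1+D$. Then there are bounded measurable sets $A'\subset A$ and $B'\subset B$ such that
\begin{itemize}
\item $|A'|=|B'|\geq1-O_{n,\lambda}(D+s^{2/(n+1)})$, and
\item $|\lambda\co(A')+(1-\lambda)\co(B')|\leq|A'|+4D+O_{n,\lambda}(s^{2/(n+1)})$.
\end{itemize}
\end{thm}

Here $\co$ denotes the closed convex hull. We first derive the main results from these two statements.

\begin{proof}[Proof of Theorem~\ref{thm:robust}]
Put $D=\delta+\eps^{2/(n+3)}$. If $P=Q=K$ is any body of volume one, both left-hand sides are at most $6+\delta$. We may therefore assume that $D$ is small in terms of $n$ and $\lambda$.

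Let $s=\eps^{(n+1)/(n+3)}$, so that $\eps/s=s^{2/(n+1)}=\eps^{2/(n+3)}$. By \eqref{eq:V} we have $V_s(A,B)\leq1+D$. Take $A',B'$ from Theorem~\ref{thm:popular}, and set $m=|A'|$, $P=\co(A')$, $Q=\co(B')$ and $W=\lambda P+(1-\lambda)Q$. Then $1-m=O_{n,\lambda}(D)$ and
$$|W|\leq m+\Gamma,\qquad\text{where }\Gamma=4\delta+O_{n,\lambda}(\eps^{2/(n+3)}).$$
Since $|P|,|Q|\geq m$ and $\lambda|P|^{1/n}+(1-\lambda)|Q|^{1/n}\leq|W|^{1/n}$, both $|P|$ and $|Q|$ are at most $m+O_{n,\lambda}(D)$. This bounds $|A\triangle P|$ and $|B\triangle Q|$. Also $\Exc(A',B',C\cap W)\leq\eps$, so Lemma~\ref{lem:lower} gives $|C\cap W|\geq m-O_n(D)$. Hence $|C\triangle W|=O_{n,\lambda}(D)$, which proves \eqref{eq:linear}.

Next, apply Theorem~\ref{thm:FMP} to $\lambda P$ and $(1-\lambda)Q$. Here $\sigma\leq2/\lambda$ and the deficit is at most $2\Gamma$. So $Q$ has a homothetic copy of volume $|P|$ within $O_n(\sqrt{\Gamma/\lambda})$ of $P$. Choose a translate $Q_0=Q-w$ that contains this copy or is contained in it. Then
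$$|P\triangle Q_0|\leq O_n\big(\sqrt{\Gamma/\lambda}\big)+O_{n,\lambda}(D).$$
The set $W_0=W-(1-\lambda)w=\lambda P+(1-\lambda)Q_0$ contains $P\cap Q_0$ and has volume at most $|P|+\Gamma$. Thus $|W_0\triangle P|\leq\Gamma+2|P\setminus Q_0|$. Let $K$ be a dilate of $P$ about one of its points, with $|K|=1$, so that $|K\triangle P|=O_{n,\lambda}(D)$. Now \eqref{eq:root} follows from \eqref{eq:linear} and the triangle inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $r_3=1$ and $r_1=\lambda$. Let $A=E_1/\lambda$, $B=E_2/(1-\lambda)$ and $C=E_3$. These sets have measure one, and
$$\int_{E_3}\one_{E_1}*\one_{E_2}\,dx=\big(1-\Exc(A,B,C)\big)|E_1||E_2|.$$
Apply \eqref{eq:root} with $\delta=0$, and take $v_1=0$ and $v_2=v_3=(1-\lambda)w$. This gives $\Asym(E_1,E_2,E_3)=O_{n,\lambda}(\eps^{1/(n+3)})$ for every $\eps\in(0,1]$ with $\eps\geq\Exc(A,B,C)$, which is the desired inequality. Optimality is shown in Section~\ref{sec:sharp}.
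\end{proof}

\subsection{Structure of the paper}

Section~\ref{sec:notation} fixes notation, and Section~\ref{sec:overview} outlines the proof of Theorem~\ref{thm:popular}. In Section~\ref{sec:proof} we reduce that theorem to two propositions, prove the propositions, and then prove the remaining lemmas, including Lemma~\ref{lem:lower}. Section~\ref{sec:sharp} contains the examples.

\section{Notation}\label{sec:notation}

From now on $n$ and $\lambda\in(0,1/2]$ are fixed, and all sets are measurable. We abbreviate
$$x\oplus y:=\lambda x+(1-\lambda)y,\qquad X\oplus Y:=\lambda X+(1-\lambda)Y,\qquad\beta:=\frac2{n+1}.$$
We write $U_r$ for the closed ball of radius $r$ about the origin, $g_X$ for the centroid of $X$, and $h_K(u)=\sup_{x\in K}x\cdot u$ for the support function of $K$.

A change of variables in the convolution gives
\begin{equation}\label{eq:rho}
\rho_{A,B}(z)=\big|\{w\in\R^n:\ z+(1-\lambda)w\in A,\ z-\lambda w\in B\}\big|.
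\end{equation}
The function $\rho_{A,B}$ is continuous and vanishes outside $A\oplus B$. Its integral over a set $E$ is the measure of $\{(x,y)\in A\times B:x\oplus y\in E\}$. It is additive over disjoint unions in each of $A$ and $B$, and
\begin{equation}\label{eq:rhomax}
\rho_{A,B}\leq\lambda^{-n}\min\{|A|,|B|\}.
\end{equation}
The quantity $V_s(A,B)$ is non-decreasing in $A$ and $B$, and non-increasing in $s$.

\begin{defn}\label{def:tight}
A triple $(A,B,C)$ is \emph{$\kappa$-tight} if
\begin{itemize}
\item $0<|A|=|B|<\infty$ and $|C|\leq(1+\kappa)|A|$,
\item $|\{y\in B:x\oplus y\notin C\}|\leq2\kappa|A|$ for every $x\in A$, and
\item $|\{x\in A:x\oplus y\notin C\}|\leq2\kappa|A|$ for every $y\in B$.
\end{itemize}
\end{defn}

\section{Theorem~\ref{thm:popular}: structure of the proof}\label{sec:overview}

The plan is to apply a \emph{qualitative} stability result, with one fixed accuracy, at every scale and in every direction.

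\begin{enumerate}
\item We delete parts of $A$ and $B$ for as long as this lowers $V_s$ by more than $1+\kappa$ times the measure deleted, where $\kappa$ is a small constant. By Lemma~\ref{lem:lower}, the total loss is $O(D+s^\beta)$. Selecting a competitor by such a penalised removal is the ``shaving'' technique of Figalli, van Hintum and Tiba \cite{FvHT25}, who use it for the sup-convolution of a function with itself. We apply it to two sets and their popular sums.

\item Cut caps of equal measure $v\geq s/\kappa$ from the remaining sets by parallel hyperplanes, as in the Hadwiger-Ohmann proof of the Brunn-Minkowski inequality \cite{HO56}. Since deleting these caps is not profitable, they form a $\kappa$-tight triple with their popular sums.

\item By a removal argument and Theorem~\ref{thm:FJ}, the two caps are close to translates of one convex body. In particular, the weighted average of their centroids is a popular sum.

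\item For fixed $v$, these averages form the boundary of a convex set $W(v)$. As $v$ grows, $W(v)$ shrinks to a point, so the boundaries sweep out all of $W(s/\kappa)$. Thus \emph{every} point of $W(s/\kappa)$ is a popular sum, which bounds its volume from above.

\item Tight caps have no outlying points. It follows that $W(s/\kappa)$ reaches at least halfway from $W(Ls/\kappa)$ to the sum of the two convex hulls, for some constant $L$.

\item Lemma~\ref{lem:lower} bounds $|W(Ls/\kappa)|$ from below, and the Brunn-Minkowski inequality then bounds the sum of the convex hulls from above.
\end{enumerate}

The accuracy of the qualitative result affects only the constants. This is why the removal lemma has no effect on the exponents.

\section{Proof of Theorem~\ref{thm:popular}}\label{sec:proof}

\subsection{Reduction from Theorem~\ref{thm:popular} to Propositions~\ref{prop:shave} and \ref{prop:tight}}

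\begin{prop}\label{prop:shave}
Let $\kappa\in(0,1]$, $s>0$ and $D\geq0$, and let $|A|=|B|=1$ and $V_s(A,B)\leq1+D$. Then there are $A'\subset A$ and $B'\subset B$ of the same measure $m$ such that, with $S=\{\rho_{A',B'}\geq s\}$, the following hold.
\begin{enumerate}
\item[(i)] $1-m\leq\kappa^{-1}(D+O_n(s^\beta))$ and $V_s(A',B')\leq m+D$.
\item[(ii)] $|\{y\in B':x\oplus y\notin S\}|\leq2s$ for every $x\in A'$, and $|\{x\in A':x\oplus y\notin S\}|\leq2s$ for every $y\in B'$.
\item[(iii)] $|S|\leq(1+\kappa)m$. Moreover, if $|\{x\in A':x\cdot u>a\}|=|\{y\in B':y\cdot u>b\}|=v$ for some unit vector $u$ and $a,b\in\R$, then
$$|\{z\in S:z\cdot u>\lambda a+(1-\lambda)b\}|\leq(1+\kappa)v.$$
\end{enumerate}
\end{prop}

\begin{prop}\label{prop:tight}
There are $\kappa\in(0,1)$ and $R\geq2$, depending only on $n$ and $\lambda$, such that the following holds. If $(A,B,C)$ is $\kappa$-tight, then $A$ and $B$ are bounded, and
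\begin{enumerate}
\item[(a)] $\rho_{A,B}(g_A\oplus g_B)\geq\kappa|A|$,
\item[(b)] for $X\in\{A,B\}$, $u\in\R^n$ and $a\in\R$,
$$\sup_{x\in X}\,(x-g_X)\cdot u\leq\frac R{|X|}\int_X|x\cdot u-a|\,dx.$$
\end{enumerate}
\end{prop}

\begin{proof}[Proof that Propositions~\ref{prop:shave} and \ref{prop:tight} imply Theorem~\ref{thm:popular}]
Take $\kappa$ and $R$ from Proposition~\ref{prop:tight}. Fix $k\in\mathbb N$ with $(1-1/R)^k\leq1/2$, and put $L=2^k$ and $v_0=s/\kappa$. Apply Proposition~\ref{prop:shave} with this $\kappa$. By (i), the sets $A',B'$ satisfy the first conclusion of the theorem. To lighten the notation we now call them $A,B$, and we write $\rho=\rho_{A,B}$. If $d$ is small enough, then $Lv_0\leq1/2\leq m$.

Since $s\leq\kappa m$, parts (ii) and (iii) show that $(A,B,S)$ is $\kappa$-tight. So $A$ and $B$ are bounded. Let $P=\co(A)$ and $Q=\co(B)$.

For a unit vector $u$ and $v\in(0,m]$, choose real numbers $a(u,v)$ and $b(u,v)$ such that the caps
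$$A(u,v):=\{x\in A:x\cdot u>a(u,v)\},\qquad B(u,v):=\{y\in B:y\cdot u>b(u,v)\}$$
have measure $v$. The set $A(u,v)\oplus B(u,v)$ lies in the half-space
$$H(u,v):=\{z:z\cdot u>\lambda a(u,v)+(1-\lambda)b(u,v)\}.$$
For $v\geq v_0$ we have $2s\leq2\kappa v$, so (ii) and (iii) give that
\begin{equation}\label{eq:capstight}
\big(A(u,v),\,B(u,v),\,S\cap H(u,v)\big)\ \text{ is $\kappa$-tight for all $u$ and all }v\in[v_0,m].
\end{equation}

We organise the centroids of the caps by means of Ulam floating bodies, also called metronoids \cite{HSW18}. Let
$$M_A(v):=\left\{\frac1v\int xf(x)\,dx:\ 0\leq f\leq\one_A,\ \int f\,dx=v\right\}.$$
This set is compact and convex, being a continuous linear image of a weakly compact convex subset of $L^2(A)$. For any $f$ as in the definition,
$$\int\big(x\cdot u-a(u,v)\big)\big(\one_{A(u,v)}-f\big)\,dx\geq0,$$
with equality only if $f=\one_{A(u,v)}$ almost everywhere. Hence the centroid of $A(u,v)$ is the unique maximizer of $x\cdot u$ on $M_A(v)$, and
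\begin{equation}\label{eq:support}
h_{M_A(v)}(u)=\frac1v\int_{A(u,v)}x\cdot u\,dx\geq a(u,v).
\end{equation}
For fixed $u$ the caps are nested, so $v\mapsto v\,h_{M_A(v)}(u)$ is Lipschitz with constant $\sup_{x\in A}|x|$. Also $M_A(m)=\{g_A\}$. Define $M_B(v)$ in the same way, and set
$$W(v):=M_A(v)\oplus M_B(v).$$

\begin{clm}\label{clm:sweep}
$W(v_0)\subset S$, and consequently $|W(v_0)|\leq m+D$.
\end{clm}

\begin{proof}[Proof of Claim]
Let $z\in W(v_0)$, and consider the continuous function
$$\varphi(v)=\max_{|u|=1}\big(z\cdot u-h_{W(v)}(u)\big),\qquad v\in[v_0,m].$$
We have $\varphi(v_0)\leq0$, while $\varphi(m)\geq0$ because $W(m)$ is a single point. Pick $v$ with $\varphi(v)=0$. Then $z\in W(v)$, and $z\cdot u=h_{W(v)}(u)$ for some unit vector $u$.

Write $z=x\oplus y$ with $x\in M_A(v)$ and $y\in M_B(v)$. Both points must maximize the scalar product with $u$ on their respective sets, so they are the centroids of $A(u,v)$ and $B(u,v)$. By \eqref{eq:capstight} and Proposition~\ref{prop:tight}(a),
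$$\rho(z)\geq\rho_{A(u,v),B(u,v)}(z)\geq\kappa v\geq s.$$
Thus $z\in S$. The volume bound follows from \eqref{eq:V} and (i).
\end{proof}

\begin{clm}\label{clm:half}
$\frac12(P\oplus Q)+\frac12W(Lv_0)\subset W(v_0)$.
\end{clm}

\begin{proof}[Proof of Claim]
Fix a unit vector $u$, and write $h(v)=h_{M_A(v)}(u)$ and $e(v)=h_P(u)-h(v)\geq0$. Let $v_0\leq v\leq m/2$. On the cap $X=A(u,2v)$ the supremum of $x\cdot u$ is $h_P(u)$, and its mean is $h(2v)$. The level $a(u,v)$ divides $X$ into two parts of measure $v$, the upper one being $A(u,v)$. Therefore
$$\int_X|x\cdot u-a(u,v)|\,dx=v\,h(v)-\big(2v\,h(2v)-v\,h(v)\big)=2v\big(e(2v)-e(v)\big).$$
By \eqref{eq:capstight} and Proposition~\ref{prop:tight}(b), we get $e(2v)\leq R\,(e(2v)-e(v))$, that is,
$$e(v)\leq(1-1/R)\,e(2v).$$
Applying this $k$ times gives $e(v_0)\leq\frac12e(Lv_0)$. As $u$ was arbitrary, $\frac12P+\frac12M_A(Lv_0)\subset M_A(v_0)$. The same holds for $Q$ and $M_B$, and the claim follows by adding the two inclusions with weights $\lambda$ and $1-\lambda$.
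\end{proof}

\begin{clm}\label{clm:large}
$|W(Lv_0)|\geq m-D-O_{n,\lambda}(s^\beta)$.
\end{clm}

\begin{proof}[Proof of Claim]
Put $v=Lv_0$ and $t=2\lambda^{-n}v$, so that $s\leq t=O_{n,\lambda}(s)$. If $z\notin W(v)$, then $z\cdot u>h_{W(v)}(u)$ for some unit vector $u$, and \eqref{eq:support} shows that $z\in H(u,v)$. So in every representation $z=x\oplus y$ with $x\in A$ and $y\in B$, either $x\in A(u,v)$ or $y\in B(u,v)$. By \eqref{eq:rhomax},
$$\rho(z)\leq\rho_{A(u,v),B}(z)+\rho_{A,B(u,v)}(z)\leq t.$$
Hence $W(v)\supset\{\rho>t\}$. Now integrate the pointwise inequality
$$\one_{\{\rho>t\}}\geq2\min\{\rho/(2t),1\}-\min\{\rho/t,1\}$$
to obtain $|W(v)|\geq2V_{2t}(A,B)-V_t(A,B)$. By Lemma~\ref{lem:lower}, $V_{2t}(A,B)\geq m-O_n(t^\beta)$. By (i), $V_t(A,B)\leq V_s(A,B)\leq m+D$. The claim follows.
\end{proof}

Claim~\ref{clm:half} and the Brunn-Minkowski inequality give $|P\oplus Q|\cdot|W(Lv_0)|\leq|W(v_0)|^2$. Let $\theta=O_{n,\lambda}(s^\beta)$ be the error term in Claim~\ref{clm:large}. For $d$ small we have $D+\theta\leq m/10$, and so
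$$|P\oplus Q|\leq\frac{(m+D)^2}{m-D-\theta}=m+\frac{3mD+D^2+m\theta}{m-D-\theta}\leq m+4D+2\theta.$$
This is the second conclusion of the theorem.
\end{proof}

\subsection{Shaving: Proof of Proposition~\ref{prop:shave}}

\begin{proof}[Proof of Proposition~\ref{prop:shave}]
By a \emph{subpair} of $(A,B)$ we mean a pair of sets $X\subset A$, $Y\subset B$ with $|X|=|Y|$. For such a pair let
$$\Phi(X,Y):=V_s(X,Y)-(1+\kappa)|X|\geq-2.$$
Start from $(A_0,B_0)=(A,B)$. Given $(A_j,B_j)$, let $\mu_j$ be the infimum of $\Phi$ over its subpairs, and choose one of them, $(A_{j+1},B_{j+1})$, with
$$\Phi(A_{j+1},B_{j+1})\leq\min\{\Phi(A_j,B_j),\ \mu_j+2^{-j}\}.$$
Let $A'=\bigcap_jA_j$ and $B'=\bigcap_jB_j$. These sets have the same measure $m$, and
$$0\leq V_s(A_j,B_j)-V_s(A',B')\leq\frac{|A_j|^2-m^2}s\longrightarrow0.$$
So $\Phi(A_j,B_j)$ decreases to $\Phi(A',B')$, and $\Phi(A',B')\leq\mu_j+2^{-j}$ for all $j$. Every subpair $(X,Y)$ of $(A',B')$ is a subpair of each $(A_j,B_j)$, and therefore satisfies $\Phi(X,Y)\geq\Phi(A',B')$. In other words,
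\begin{equation}\label{eq:minimal}
V_s(A',B')-V_s(X,Y)\leq(1+\kappa)(m-|X|).
\end{equation}

For (i), the inequality $\Phi(A',B')\leq\Phi(A,B)\leq D-\kappa$ reads
$$V_s(A',B')\leq m+D-\kappa(1-m).$$
This gives the second bound, and together with Lemma~\ref{lem:lower} it gives the first.

For (ii), let $E$ be the set of $x\in A'$ for which $|\{y\in B':x\oplus y\notin S\}|>2s$. Take $X=A'\setminus E$ and any $Y\subset B'$ with $|Y|=|X|$. Outside $S$ the truncation in the definition of $V_s$ has no effect, so
$$V_s(A',B')-V_s(X,Y)\geq V_s(A',B')-V_s(X,B')\geq\frac1s\int_{\R^n\setminus S}\rho_{E,B'}\,dz.$$
If $|E|>0$, the right-hand side exceeds $2|E|$, contradicting \eqref{eq:minimal}. So $E$ is null, and the same holds for the corresponding subset of $B'$. Deleting these two null sets changes none of the quantities involved, and gives (ii) at every point.

For (iii), taking $X=Y=\emptyset$ in \eqref{eq:minimal} gives $|S|\leq V_s(A',B')\leq(1+\kappa)m$. Next take $X=\{x\in A':x\cdot u\leq a\}$ and $Y=\{y\in B':y\cdot u\leq b\}$. Then $\rho_{X,Y}\leq\rho_{A',B'}$ everywhere, and $\rho_{X,Y}=0$ on $H=\{z:z\cdot u>\lambda a+(1-\lambda)b\}$. Hence
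$$|S\cap H|\leq V_s(A',B')-V_s(X,Y)\leq(1+\kappa)v.\qedhere$$
\end{proof}

\subsection{Tight triples: Proof of Proposition~\ref{prop:tight}}

We need a continuous version of Shao's theorem \cite[Theorem 1.1]{Sha19}, for sets that may have different sizes. It is proved in the next subsection.

\begin{lem}\label{lem:removal}
For all $\Lambda\geq1$ and $\eta>0$ there is $\xi=\xi_{n,\Lambda,\eta}>0$ such that the following holds. Let $X,Y,Z\subset\R^n$ satisfy $\Lambda^{-1}\leq|X|,|Y|\leq\Lambda$ and $|Z|\leq\Lambda$, and suppose that
$$|\{(x,y)\in X\times Y:x+y\notin Z\}|\leq\xi.$$
Then there are finite unions of cubes $X',Y'$ with $|X\triangle X'|+|Y\triangle Y'|\leq\eta$ and $|X'+Y'|\leq|Z|+\eta$.
\end{lem}

\begin{proof}[Proof of Proposition~\ref{prop:tight}]
The hypothesis and the conclusions are unchanged if we apply one invertible linear map to all three sets. They are also unchanged if we translate $A,B,C$ by $p$, $q$ and $p\oplus q$. In particular, we may assume $|A|=|B|=1$. We will take $\eta>0$ small in terms of $n$ and $\lambda$, and then $\kappa\leq\eta$ small in terms of $n$, $\lambda$ and $\eta$.

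Tightness gives $\Exc(A,B,C)\leq2\kappa$. Apply Lemma~\ref{lem:removal} to $\lambda A$, $(1-\lambda)B$ and $C$, rescale the two resulting sets, and trim the larger one by a half-space so that their measures agree. This produces sets $A_1,B_1$ of equal measure for which
$$|A\triangle A_1|+|B\triangle B_1|\qquad\text{and}\qquad|A_1\oplus B_1|-|A_1|$$
are as small as we wish, provided $\kappa$ is small. By Theorem~\ref{thm:FJ}, after translating we find a convex body $K$ with
$$|K|=1,\qquad g_K=0,\qquad|A\triangle K|\leq\eta,\qquad|B\triangle K|\leq\eta.$$
Since $K-K\subset(n+1)K$ for a body with centroid at the origin, John's theorem lets us apply a volume-preserving linear map so that $U_r\subset K\subset U_{r'}$. Here $r,r'>0$ depend only on $n$.

We first show that $A,B\subset U_{r''}$, where $r''=2r'/\lambda$. We have
$$\Exc(K,K,C\cap K)\leq\Exc(A,B,C)+|K\setminus A|+|K\setminus B|\leq4\eta.$$
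So Lemma~\ref{lem:lower} gives $|C\cap K|\geq1-O_n(\eta^{2/(n+3)})$. As $|C|\leq1+\kappa$, for small $\eta$ this implies
\begin{equation}\label{eq:outside}
|C\setminus K|<\lambda^n/2.
\end{equation}
Suppose that $x\in A$ and $|x|>r''$. Then $|x\oplus y|>r'$, and so $x\oplus y\notin K$, for every $y\in K$. By tightness, the points $y\in B\cap K$ with $x\oplus y\in C$ have measure at least $1-\eta-2\kappa\geq1/2$. Hence $|C\setminus K|\geq(1-\lambda)^n/2$, contradicting \eqref{eq:outside}. In the same way, a point of $B$ outside $U_{r''}$ would give $|C\setminus K|\geq\lambda^n/2$.

It follows that $|g_A|=|\int_Ax\,dx-\int_Kx\,dx|\leq r''\eta\leq r/2$, and likewise $|g_B|\leq r/2$. For $z=g_A\oplus g_B$ and $|w|\leq r/2$, both $z+(1-\lambda)w$ and $z-\lambda w$ lie in $K$. By \eqref{eq:rho} and \eqref{eq:rhomax},
$$\rho_{A,B}(z)\geq\rho_{K,K}(z)-\rho_{K\setminus A,K}(z)-\rho_{K,K\setminus B}(z)\geq|U_{r/2}|-2\lambda^{-n}\eta.$$
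For small $\eta$ the right-hand side is at least $\eta\geq\kappa$, which proves (a).

For (b) we may assume $|u|=1$. The left-hand side is then at most $2r''$. Let $t=\frac14(2r'')^{1-n}$. The slab $\{|x\cdot u-a|\leq t\}$ meets $U_{r''}$ in measure at most $1/2$, so $\int_X|x\cdot u-a|\,dx\geq t/2$. Thus (b) holds with $R=\max\{2,4r''/t\}$.
\end{proof}

\subsection{Proof of Lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:lower}]
First let $m=1$, and let $U_r$ be the ball of volume one. Take $C=\{\rho_{A,B}\geq s\}$. The Riesz-Sobolev inequality gives $\Exc(A,B,C)\geq\Exc(U_r,U_r,C^*)$, so by \eqref{eq:V},
$$V_s(A,B)=|C|+\frac{\Exc(A,B,C)}s\geq|C^*|+\frac{\Exc(U_r,U_r,C^*)}s\geq|\{\rho_{U_r,U_r}\geq s\}|.$$
Let $|z|<r$ and $\gamma=r^2-|z|^2$, and let $e$ be a unit vector with $z\in\R e$. Consider the cylinder of vectors $w$ with
$$|w\cdot e|\leq\frac{\gamma}{4r}\qquad\text{and}\qquad|w-(w\cdot e)e|\leq\frac{\sqrt\gamma}2.$$
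Since $\gamma\leq r^2$, such vectors satisfy $|w|^2\leq\gamma/2$ and $2|z\cdot w|\leq\gamma/2$. So $z+tw\in U_r$ whenever $|t|\leq1$, and \eqref{eq:rho} gives $\rho_{U_r,U_r}(z)\geq\Omega_n(\gamma^{(n+1)/2})$. Thus $\rho_{U_r,U_r}\geq s$ on all of $U_r$ except a shell of volume $O_n(s^\beta)$, as required.

The case $m=0$ is trivial. For $0<m\leq1$, scaling gives
$$V_s(A,B)=m\,V_{s/m}\big(m^{-1/n}A,\,m^{-1/n}B\big)\geq m-O_n(m^{1-\beta}s^\beta)\geq m-O_n(s^\beta).$$
The last assertion of the lemma follows from \eqref{eq:V} with $s=\eps^{(n+1)/(n+3)}$.
\end{proof}

For Lemma~\ref{lem:removal} we follow Shao \cite{Sha19} and use the graph construction of Kr\'al', Serra and Vena \cite{KSV09}. We recall the triangle removal lemma of Ruzsa and Szemer\'edi \cite{RS78}.

\begin{lem}[Triangle removal lemma]
For every $\zeta>0$ there is $\zeta'>0$ such that any graph with $M$ vertices and at most $\zeta'M^3$ triangles can be made triangle-free by deleting at most $\zeta M^2$ edges.
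\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:removal}]
Implied constants in this proof depend on $n$ and $\Lambda$. The quantity $|X||Y|-\int_Z\one_X*\one_Y$ is continuous in the three sets with respect to symmetric difference. So, at the cost of a factor $2$ in $\Lambda$, $\xi$ and $\eta$, we may assume that
$$X=\cX+[0,h)^n,\qquad Y=\cY+[0,h)^n,\qquad Z=\cZ+[0,h)^n$$
for some $h>0$ and finite sets $\cX,\cY,\cZ\subset h\mathbb Z^n$. With $N=h^{-n}$, the sizes $\#\cX$ and $\#\cY$ are comparable to $N$, and $\#\cZ=O(N)$.

Let $\cZ^\circ=\{z\in\cZ:z+h\{0,1\}^n\subset\cZ\}$, and call $(x,y)\in\cX\times\cY$ \emph{bad} if $x+y\notin\cZ^\circ$. The sum of uniform points of the cubes at $x$ and $y$ falls in each of the $2^n$ possible cubes with probability $2^{-n}$. So a bad pair contributes at least $2^{-n}N^{-2}$ to the measure in the hypothesis, and there are $O(\xi N^2)$ bad pairs.

Let $\cX_1$ consist of the points of $\cX$ that lie in at most $\#\cY/8$ bad pairs, and define $\cY_1$ symmetrically. Each of these sets omits $O(\xi N)$ points. We take $\xi$ so small that $\#\cX_1\geq\#\cX/2$ and at most a quarter of all pairs are bad.

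If $x\in\cX_1$ and $y\in\cY_1$, then for at least half of the pairs $(x',y')\in\cX\times\cY$, none of $(x,y')$, $(x',y')$, $(x',y)$ is bad. These pairs give distinct representations
$$x+y=(x+y')-(x'+y')+(x'+y)$$
by three elements of $\cZ$. Hence $\#(\cX_1+\cY_1)\leq2(\#\cZ)^3/(\#\cX\,\#\cY)=O(N)$. Similarly, for $x_1,x_2\in\cX_1$ the identity $x_1-x_2=(x_1+y')-(x_2+y')$ gives at least $\#\cY/2$ representations by two elements of $\cZ$. Hence $\#(\cX_1-\cX_1)=O(N)$.

Form a tripartite graph on disjoint copies of $\cX_1-\cX_1$, $\cX_1$ and $\cX_1+\cY_1$. Its number of vertices is comparable to $N$. For vertices $p_1,p_2,p_3$ in the three respective parts, join
$$p_1p_2\ \text{ if }p_2-p_1\in\cX_1,\qquad p_2p_3\ \text{ if }p_3-p_2\in\cY_1,\qquad p_1p_3\ \text{ if }p_3-p_1\notin\cZ^\circ,$$
and label each edge by the difference that defines it. The triangles are exactly the triples $(p-x,p,p+y)$ with $p\in\cX_1$ and $(x,y)\in\cX_1\times\cY_1$ bad, so there are $O(\xi N^3)$ of them. Given $\zeta>0$, if $\xi$ is small enough we can destroy all triangles by deleting $O(\zeta N^2)$ edges.

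Let $\cH$ be the set of vectors that label at least $\#\cX_1/3$ deleted edges. Then $\#\cH=O(\zeta N)$. A bad pair $(x,y)\in\cX_1\times\cY_1$ gives $\#\cX_1$ edge-disjoint triangles with labels $x$, $y$ and $x+y$. Each of them loses an edge, so one of these three vectors lies in $\cH$. It follows that
$$(\cX_1\setminus\cH)+(\cY_1\setminus\cH)\subset\cZ^\circ\cup\cH.$$
Put $X'=(\cX_1\setminus\cH)+[0,h)^n$ and $Y'=(\cY_1\setminus\cH)+[0,h)^n$. Then $|X\triangle X'|+|Y\triangle Y'|=O(\xi+\zeta)$. Moreover $X'+Y'\subset Z\cup(\cH+[0,2h)^n)$, which has measure at most $|Z|+O(\zeta)$. Choosing $\zeta$ and then $\xi$ small completes the proof.
\end{proof}

\section{Optimality of the exponents}\label{sec:sharp}

In this section implied constants depend on $n$ and $\lambda$. Both examples use the fact that a cap of height $t$ in a fixed ball has volume $O(t^{(n+1)/2})$.

\subsection{Distance to a convex body}

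Let $n\geq1$, let $t>0$ be small, and consider
$$A=U_1\setminus G,\qquad G=\{z:1-2t<|z|<1-t\}.$$
If $z\in G$ and $z=x\oplus y$ with $x,y\in U_1$, then $x\cdot z/|z|\geq1-2t/\lambda$. So \eqref{eq:rhomax} gives $\rho_{A,A}=O(t^{(n+1)/2})$ on $G$, and
$$\Exc(A,A,A)=O(t^{(n+3)/2}).$$

On the other hand, $|A\triangle P|=\Omega(t)$ for every convex set $P$. Indeed, if $0\notin P$, then $P$ misses half of $A$. If $0\in P$, then on each ray from the origin $P$ either contains all points of $G$ or misses all points with $1-t<|z|\leq1$.

After rescaling, the triple $(A,A,A)$ shows that the exponent $2/(n+3)$ in \eqref{eq:linear} and Corollary~\ref{cor:midpoint} cannot be increased. The triple $(A,A,U_1)$ has no exceptional pairs and $\delta=O(t)$, so the same is true of the exponent of $\delta$.

\subsection{Distance to a common convex body}

Let $n\geq2$, let $A=U_r$ be the ball of volume one, and let $B=TA$, where $T=\operatorname{diag}(e^t,e^{-t},1,\dots,1)$ and $t>0$ is small. The function $w\mapsto|A\cap(B+w)|$ is even and log-concave, so
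\begin{equation}\label{eq:far}
\inf_w|A\triangle(B+w)|=|A\triangle B|=\Omega(t).
\end{equation}
Put $W=A\oplus B$ and $T_\lambda=\lambda I+(1-\lambda)T$. For unit vectors $u$, a Taylor expansion gives
$$h_W(u)=r\big(\lambda+(1-\lambda)|Tu|\big)\leq r|T_\lambda u|+O(t^2).$$
Since $\det T_\lambda=1+O(t^2)$, we get $1\leq|W|\leq1+O(t^2)$. By \eqref{eq:far}, the triple $(A,B,W)$ shows that the square root of $\delta$ in \eqref{eq:root} is necessary.

Finally, let $C=(1-\theta)W$, where $\theta=O(t^2)$ is chosen so that $|C|=1$. If $z\in W\setminus C$, then $z\cdot u>(1-\theta)h_W(u)$ for some unit vector $u$. Every representation $z=x\oplus y$ with $x\in A$ and $y\in B$ then has $x\cdot u\geq r-O(t^2)$. Hence $\rho_{A,B}=O(t^{n+1})$ on $W\setminus C$, which has measure $O(t^2)$, and so
$$\Exc(A,B,C)=O(t^{n+3}).$$
Together with \eqref{eq:far}, this shows that the exponent $1/(n+3)$ in \eqref{eq:root} cannot be increased. The borderline triple $(\lambda A,(1-\lambda)B,C)$ has $\Asym=\Omega(t)$ and relative deficit $O(t^{n+3})$, which proves the last assertion of Theorem~\ref{thm:main}.

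\end{document}
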